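\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\f}{\frac}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}^{1,2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Finite time blow-up below the mountain pass level for Sobolev critical Schr\"odinger equations: The case of prescribed mass and the case of infinite mass}
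\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation
$$
 i\partial_t\psi+\Delta\psi+\mu|\psi|^{q-2}\psi+|\psi|^{2^*-2}\psi=0,\qquad x\in\R^N,
$$
with $N\ge3$, $\mu\ge0$ and $2<q<2^*=\f{2N}{N-2}$. For $\mu>0$, in the usual ranges of the mass, we prove that every $H^1$ solution which lies below the mountain pass level of the normalized problem, on the far side of the pass, blows up in finite time. No symmetry and no spatial decay are assumed, and the lifespan is bounded in terms of the mass and the energy alone. For $\mu=0$ the mass need not be finite: every $\cD$ solution with less energy and more kinetic energy than the Aubin--Talenti function blows up in finite time. Thus the blow-up half of the Kenig--Merle dichotomy holds in the whole energy space, in every dimension $N\ge3$. The proofs rest on a virial field which is built scale by scale from the density $|\psi|^2$, and which dilates every concentration of $\psi$ in at least $N-1$ directions.

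\vskip2mm\noindent
{\bf Keywords:} Nonlinear Schr\"odinger equation; Normalized solution; Sobolev critical growth; Finite time blow-up; Infinite variance.

\vskip2mm\noindent
{\bf Mathematics Subject Classification.} 35Q55, 35B44, 35B33, 35J20
\end{abstract}

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{NLS}
\left\{\begin{array}{ll}
 i\partial_t\psi+\Delta\psi+\mu|\psi|^{q-2}\psi+|\psi|^{2^*-2}\psi=0, & x\in\R^N,\\
 \psi(0)=u_0,
\end{array}\right.
\end{equation}
where $N\ge3$, $\mu\ge0$ and $2<q<2^*$. The datum is complex valued and belongs to $H^1(\R^N)$, or only to $\cD(\R^N)=\dot H^1(\R^N)$ if $\mu=0$. There is a unique solution on a maximal interval $I_{\max}$ which is continuous with values in the same space and satisfies $\nabla\psi\in L^2_{\rm loc}(I_{\max},L^{2^*})$, see \cite{CW,KV,TVZ}. It conserves the mass $\|\psi\|_2^2$, when this is finite, and the energy
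$$
 \Phi_\mu(u):=\f12\|\nabla u\|_2^2-\f\mu q\|u\|_q^q-\f1{2^*}\|u\|_{2^*}^{2^*}.
$$
We say that $\psi$ blows up in finite time if $I_{\max}$ is bounded.

Standing waves of mass $c$, or normalized solutions, are the critical points of $\Phi_\mu$ on $\cS_c:=\{u\in H^1(\R^N):\|u\|_2^2=c\}$. They are zeros of the Pohozaev functional
$$
 \cP_\mu(u):=\|\nabla u\|_2^2-\mu\gamma_q\|u\|_q^q-\|u\|_{2^*}^{2^*},\qquad \gamma_q:=\f{N(q-2)}{2q}.
$$
A main reason for studying them is that the flow preserves $\cS_c$, so the mountain pass level of $\Phi_\mu|_{\cS_c}$ should be a threshold for collapse. We prove that it is, for all data in the energy space. We begin with the earlier work.

\subsection{Mixed problem with prescribed mass}

Let $\mu>0$ and $\bar q:=2+\f4N$. We assume one of the following conditions:
\begin{itemize}
\item[(A1)] $2<q<\bar q$ and $0<c<c_0$;
\item[(A2)] $q=\bar q$ and $0<\mu\gamma_{\bar q}\,\mathcal C_{N,\bar q}^{\bar q}\,c^{2/N}<1$;
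\item[(A3)] $\bar q<q<2^*$ and $c>0$.
\end{itemize}
In (A1), following Jeanjean--Jendrej--Le--Visciglia \cite{JJLV}, $c_0$ is the value of $c$ for which the maximum of
\begin{equation}\label{c0}
 \rho\mapsto\f12-\f\mu q\,\mathcal C_{N,q}^q\,c^{q(1-\gamma_q)/2}\rho^{q\gamma_q/2-1}-\f1{2^*}\cS^{-2^*/2}\rho^{2/(N-2)}
\end{equation}
is zero, and $\rho_0$ is the maximum point for $c=c_0$. In (A2) and (A3), we fix $\rho_0>0$ so small that $\cP_\mu(u)/\|\nabla u\|_2^2$ has a positive lower bound for $u\in\cS_c$ with $\|\nabla u\|_2^2\le\rho_0$. The mountain pass level is
$$
 M_\mu(c):=\inf\left\{\Phi_\mu(u):u\in\cS_c,\ \cP_\mu(u)=0,\ \|\nabla u\|_2^2>\rho_0\right\}.
$$
Normalized solutions at this level were obtained by Soave \cite{So}, Jeanjean--Le \cite{JL} and Wei--Wu \cite{WW}. Chen--Tang \cite{CT} gave a minimax scheme and energy estimates which treat all $N\ge3$ and all $q$ together. On the dynamical side, Soave proved the following result.

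\smallskip\noindent
{\bf Theorem [S] (\cite{So})}\ \ Let $\mu c^{q(1-\gamma_q)/2}$ be below an explicit constant. Assume that $u_0\in\cS_c$ satisfies
\begin{equation}\label{B}
 \Phi_\mu(u_0)<M_\mu(c),\qquad \cP_\mu(u_0)\le0,\qquad \|\nabla u_0\|_2^2>\rho_0,
\end{equation}
and that $|x|u_0\in L^2(\R^N)$. Then $\psi$ blows up in finite time.

\smallskip
The last two conditions in \eqref{B} say that $u_0$ lies beyond the maximum of its fibering map. The condition $|x|u_0\in L^2$ comes from the virial argument of Glassey \cite{Gl}. It can often be replaced by symmetry, as in Ogawa--Tsutsumi \cite{OT} and Martel \cite{Ma}. For general data, the classical methods only give an alternative: either the solution blows up in finite time, or it is unbounded as $t\to\infty$, see \cite{DWZ,HR}. Holmer--Roudenko \cite{HR} conjectured, for the cubic equation in $\R^3$, that the first case always occurs. This was recently proved by Yang \cite{Ya}. The preprint \cite{Half} treats $|\psi|^{p-2}\psi$ with $2+\f4N<p\le2+\f4{N-1}$, that is, with scaling index $0<s_c\le\f12$. The Sobolev critical exponent corresponds to $s_c=1$. This leads to our first question.
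{\bf\begin{itemize}
\item[(Q1)] Does \eqref{B} alone force finite time blow-up, in all dimensions $N\ge3$?
\end{itemize}}
The answer is yes, with a uniform bound on the lifespan.

\begin{theorem}\label{T1}
Let $N\ge3$ and $\mu>0$, and assume {\rm(A1)}, {\rm(A2)} or {\rm(A3)}. If $u_0\in\cS_c$ satisfies \eqref{B}, then the solution of \eqref{NLS} blows up in finite time. Moreover, for every $E<M_\mu(c)$ there is $T=T(N,q,\mu,c,E)$ such that $|I_{\max}|\le T$ for all such $u_0$ with $\Phi_\mu(u_0)\le E$.
\end{theorem}

\subsection{Pure critical problem with infinite mass}

Let $\mu=0$. The role of the mountain pass solution is now played by the Aubin--Talenti function $W$, for which $\|\nabla W\|_2^2=\cS^{N/2}$ and $\Phi_0(W)=\f1N\cS^{N/2}$. Kenig--Merle \cite{KM} found that the dynamics below $\Phi_0(W)$ is decided by the size of the gradient. They showed that
\begin{equation}\label{KM}
 \Phi_0(u_0)<\Phi_0(W),\qquad \|\nabla u_0\|_2>\|\nabla W\|_2
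\end{equation}
implies finite time blow-up if $|x|u_0\in L^2$, or if $u_0$ is radial and belongs to $L^2$; see also Killip--Visan \cite{KV}. The regime of large gradient is further studied in \cite{MMYZZ}, where blow-up is understood as the divergence of the scattering norm. Since the problem is well posed in $\cD(\R^N)$, one asks:
{\bf\begin{itemize}
\item[(Q2)] Does \eqref{KM} force finite time blow-up for every $u_0\in\cD(\R^N)$?
\end{itemize}}

\begin{theorem}\label{T2}
Let $N\ge3$ and $\mu=0$. If $u_0\in\cD(\R^N)$ satisfies \eqref{KM}, then the solution of \eqref{NLS} blows up in finite time. If in addition $u_0\in L^2(\R^N)$ and $\Phi_0(u_0)\le E<\Phi_0(W)$, then $|I_{\max}|\le C(N,E)\|u_0\|_2^2$.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item The level in \eqref{B} is optimal. A normalized solution attaining $M_\mu(c)$ satisfies the other two conditions and gives a global solution.
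\item Glassey's argument uses the field $X=x$, which is unbounded. We construct a bounded field $X$, depending on $|\psi(t)|^2$. Up to small errors, it satisfies $0\le\sym DX\le\Id$ everywhere, and $\dv X\ge N-1$ wherever the critical term matters. One direction is given up, because the density may look like a filament. This does not lower the threshold: dilating a bubble in only $N-1$ directions still carries it over the mountain pass (Lemma \ref{coer}).
\item Virial weights depending on the solution go back to the interaction Morawetz inequality \cite{CKSTT}. The closest results, \cite{Ya,Half}, are not used here. Lemma \ref{mono} is in the spirit of Huisken's monotonicity formula \cite{Hu} and uses Hamilton's matrix Harnack inequality \cite{Ha}. Lemma \ref{sq} is a standard computation of Bakry--\'Emery type \cite{BE}.
\end{enumerate}
\end{remark}

Section 2 constructs the virial field. In Section 3 we combine it with the geometry of $\Phi_\mu|_{\cS_c}$ and prove Theorem \ref{T1}. Section 4 contains the proof of Theorem \ref{T2}.

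We use the following notation.

$\bullet$ $\cS$ and $\mathcal C_{N,q}$ are the best constants in $\cS\|u\|_{2^*}^2\le\|\nabla u\|_2^2$ and $\|u\|_q\le\mathcal C_{N,q}\|\nabla u\|_2^{\gamma_q}\|u\|_2^{1-\gamma_q}$.

$\bullet$ $G_s(x):=(2\pi s)^{-N/2}e^{-|x|^2/2s}$ and $P_sh:=G_s*h$. Integrals without a domain are over $\R^N$.

$\bullet$ $\sym A$ is the symmetric part of a matrix, $A:B:=\tr(A^TB)$, and $\dv$ acts on rows.

$\bullet$ For a sequence $(y_n)_{n\ge0}$ we put $\tilde y_n:=\sum_{i=0}^n2^{i-n}y_i$. Then $\sum\tilde y_n^2\le4\sum y_n^2$.

\section{Virial fields adapted to the mass density}

Let $\psi\ne0$ solve \eqref{NLS} on a compact interval $I$. Put $\vr:=|\psi|^2$, $j:=2\,\mathrm{Im}(\bar\psi\nabla\psi)$ and $\vr(A):=\int_A\vr$. Put also $v:=j/\vr$ and $b:=\nabla\vr/\vr$, both zero where $\vr=0$. If $\|\cdot\|_\vr$ is the norm of $L^2(\vr\dd x)$, then $\|v\|_\vr^2+\|b\|_\vr^2=4\|\nabla\psi\|_2^2$. The local conservation laws read, in the sense of distributions,
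\begin{equation}\label{cons}
 \partial_t\vr=-\dv j,\qquad
 \partial_tj=-\dv\big(\vr\,v\otimes v+\vr\,b\otimes b\big)+\nabla\Delta\vr+\f4N\nabla\big(|\psi|^{2^*}+\mu\gamma_q|\psi|^q\big).
\end{equation}
They follow by mollifying the equation, since $\nabla\psi\in L^2(I,L^2\cap L^{2^*})$.

\begin{definition}\label{adapt}
Let $\eps>0$ and $u\in\cD(\R^N)$. A $\mathcal C^1$ field $\Sigma$ of symmetric matrices is \emph{$\eps$-adapted} to $u$ if, for all $x\in\R^N$ and $r>0$:
\begin{enumerate}[(a)]
\item $-\eps\,\Id\le\Sigma(x)\le(1+\eps)\Id$;
\item if $\int_{B_r(x)}|u|^2\ge\eps r^2$, then $\tr\Sigma(x)\le1+\eps$ and $|\nabla\Sigma(x)|\le\eps/r$;
\item if $\int_{B_1(x)}|u|^2\ge\eps$, then $\tr\Sigma(x)\le\eps$.
\end{enumerate}
For such a field we set
$$
 \cV(u,\Sigma):=\cP_\mu(u)-\int\Sigma\nabla|u|\cdot\nabla|u|+\f1N\int\tr\Sigma\,\big(|u|^{2^*}+\mu\gamma_q|u|^q\big).
$$
\end{definition}

This section is devoted to the following result.

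\begin{theorem}\label{field}
For $\eps\in(0,1)$ and $c>0$ there are $R_0\ge1$ and $C_0>0$, depending only on $N,\eps,c$, with the following property. Assume that
\begin{equation}\label{hyp}
 \vr(B_r(x))\le c\,(r/R_0)^2,\qquad\forall\ t\in I,\ x\in\R^N,\ r\ge R_0.
\end{equation}
Then there is a vector field $X$, belonging to $\mathcal C^1(I,W^{m,N}(\R^N))$ for every $m$, such that for all $t\in I$:
\begin{enumerate}[{\rm(i)}]
\item $|X|\le C_0\sum_{n\ge0}r_n\min\{1,r_n^{N-2}P_{3r_n^2}\vr\}$, where $r_n:=32^{-n}R_0$;
\item $\Sigma:=\Id-\sym DX$ is $\eps$-adapted to $\psi(t)$;
\item $\f{\mathrm d}{\mathrm dt}\int X\cdot j\le4\cV(\psi,\Sigma)+\eps\|\nabla\psi\|_2^2$.
\end{enumerate}
\end{theorem}

The construction uses small parameters $\delta,\eta,K$ and a large parameter $R_0=32^{n_1}$, $n_1\in\mathbb N$, chosen in this order. \emph{In this section, the constants $C$ and those in $O(\cdot)$ depend only on $N$ and $\delta$.} We put
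$$
 s_n:=r_n^2,\qquad I_n:=(s_{n+1},s_n),\qquad k_n:=1\ \text{ if }n<n_1,\qquad k_n:=2\ \text{ if }n\ge n_1 .
$$

\subsection{Gaussian regularization}

The Cauchy--Schwarz inequality gives
\begin{equation}\label{G1}
 |\nabla^mP_sh(y)|\le C_ms^{-m/2}e^{|x-y|^2/s}\big(P_s|h|^2(x)\big)^{1/2}.
\end{equation}
The Gaussian Poincar\'e inequality and one integration by parts give, for every constant $h_0$,
\begin{equation}\label{G2}
 \int G_s(x-y)\Big(1+\f{|x-y|^2}s\Big)|h(y)-h_0|^2\dd y\le C\big(sP_s|\nabla h|^2(x)+|P_sh(x)-h_0|^2\big).
\end{equation}
Let $\vr_s:=P_s\vr$. For a vector field $w\in L^2(\vr\dd x)$ let $w_s:=P_s(\vr w)/\vr_s$. Thus $b_s=\nabla\log\vr_s$, and
\begin{equation}\label{Dw}
 \vr_s(y)Dw_s(y)=\int\vr(x)w(x)\otimes\Big(\f{x-y}s-b_s(y)\Big)G_s(x-y)\dd x.
\end{equation}
The vector $sb_s(y)$ is the mean of $x-y$ for the probability measure $G_s(x-y)\vr(x)\dd x/\vr_s(y)$. By Jensen's inequality,
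\begin{equation}\label{Jen}
 e^{s|b_s|^2/4}\vr_s\le2^{N/2}\vr_{2s}.
\end{equation}

\begin{lemma}\label{sq}
Let $\xi_s:=|Db_s|+|b_s|^2$. Then
$$
 \int_0^\infty\!\!\int\vr_s|Dw_s|^2\dd y\dd s\le\|w\|_\vr^2,\qquad \int_0^\infty\!\!\int\vr_s\xi_s^2\dd y\dd s\le C\|b\|_\vr^2 .
$$
\end{lemma}

\begin{proof}
We have $(\partial_s-\f12\Delta)(\vr_s|w_s|^2)=-\vr_s|Dw_s|^2$ and $\vr_s|w_s|^2\le P_s(\vr|w|^2)$. Integrating against cut-off functions $\chi$ which tend to $1$ gives the first bound. Next, write $\vr_s|b_s|^4=\nabla\vr_s\cdot b_s|b_s|^2$ and integrate by parts against $\chi^4$. Young's inequality yields
$$
 \int\chi^4\vr_s|b_s|^4\le C\int\vr_s|Db_s|^2+C\|\nabla\chi\|_\infty^2\|b\|_\vr^2 .
$$
So the second bound follows from the first.
\end{proof}

We compare the mass at scale $r=\sqrt s$ with $K\min\{r,r^2\}$, by means of
$$
 \Theta_s:=\f{s^{N/2}\vr_s}{K\min\{\sqrt s,s\}},\qquad L_s:=\log(1+\Theta_s),\qquad\theta_s:=P_sL_s .
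$$
For $s\in I_n$ we have $\Theta_s=s^{(N-k_n)/2}\vr_s/K$. By \eqref{hyp}, $\Theta_{s_0}\le Cc/(KR_0)$. We take $R_0$ so large that
\begin{equation}\label{R0}
 \Theta_{s_0}\le1,\qquad c\le KR_0,\qquad c<\eps R_0^2 .
\end{equation}
Dropping the index $s$, put $\vt:=\Theta/(1+\Theta)$, $g:=1-L/\Theta$ and $h:=\vt-g$. Then $g,h\ge0$ and
\begin{equation}\label{gh}
 \nabla L=\vt b_s,\quad\nabla g=hb_s,\quad\nabla h=(\vt-\vt^2-h)b_s,\quad|D^2L|\le\vt\xi_s .
\end{equation}
The functions $\vr_s$ and $P_sj$ are bounded with all their derivatives, and $b_s$ grows at most linearly by \eqref{Jen}. Hence the derivatives of $b_s$ and $v_s$ of any order $m\ge0$, multiplied by $\vt$, grow at most polynomially. This justifies the integrations by parts against Gaussians below.

\begin{lemma}\label{mono}
Let $s\in I_n$, and let $Q$ be a constant symmetric matrix with $0\le Q\le\Id$ and $\tr Q\ge k_n$. Then
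$$
 \partial_s\theta_s\ge Q:D^2\theta_s+\f14\big[P_s(Q\nabla L_s\cdot\nabla L_s)+|\nabla\theta_s|^2\big].
$$
\end{lemma}

\begin{proof}
A direct computation gives
\begin{equation}\label{dth}
 \partial_s\theta_s=P_s\Big(\f{N-k_n}{2s}\vt+\Delta L+\f12|\nabla L|^2\Big).
\end{equation}
We claim that, for every unit vector $e$,
\begin{equation}\label{dir}
 P_s\Big(\f\vt s+2\partial_e^2L+(\partial_eL)^2\Big)\ge(\partial_e\theta_s)^2 .
\end{equation}
After a translation and a dilation we may take $s=1$ and evaluate at the origin. Write $\langle\cdot\rangle$ for the integral against $G_1$. Put $z:=y\cdot e$, $\beta:=b_1\cdot e$ and $m:=z+\beta$. The function $e^{|y|^2/2}\vr_1$ is a Laplace transform, hence log-convex, so $\partial_em\ge0$. From \eqref{gh} and $\langle\partial_e\,\cdot\rangle=\langle z\,\cdot\rangle$ we obtain
\begin{align*}
 \langle gm\rangle&=\langle(h+g)\beta\rangle=\partial_e\theta_1(0),\\
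 \langle h\,\partial_em\rangle&=\langle h+zh\beta-(\vt-\vt^2-h)\beta^2\rangle,\\
 \langle gm^2\rangle&=\langle g+zh\beta+2zg\beta+g\beta^2\rangle .
\end{align*}
The last two lines add up to $\langle\vt+2z\vt\beta+\vt^2\beta^2\rangle$, which is the left side of \eqref{dir}. Since $0\le g\le1$, this is at least $\langle gm^2\rangle\ge\langle gm\rangle^2$. The claim follows.

Now use $N-k_n\ge\tr(\Id-Q)$ in \eqref{dth}, and apply \eqref{dir} to the eigenvectors of $Q$. This gives
$$
 \partial_s\theta_s\ge Q:D^2\theta_s+\f12P_s(Q\nabla L\cdot\nabla L)+\f12(\Id-Q)\nabla\theta_s\cdot\nabla\theta_s .
$$
We conclude because $P_s(Q\nabla L\cdot\nabla L)\ge Q\nabla\theta_s\cdot\nabla\theta_s$.
\end{proof}

\subsection{Construction of the field}

Fix three smooth functions on $\R$:
\begin{itemize}
\item $\Upsilon\ge0$, with $\Upsilon'$ compactly supported, $\Upsilon'>0$ on $[\delta/2,2]$, $\Upsilon(1)=1$, and $\Upsilon>N+1$ outside $[-\delta,1+\delta]$;
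\item $0\le\kappa\le1$, supported in $(\delta/2,2)$, with $\kappa=1$ on $[\delta,1+\delta]$;
\item $0\le\chi\le1$, with $\chi=0$ on $(-\infty,N\delta]$ and $\chi=1$ on $[2N\delta,\infty)$.
\end{itemize}
For a symmetric matrix $\Sigma$ let $U(\Sigma):=\tr\Upsilon(\Sigma)$, $Q(\Sigma):=\kappa(\Sigma)$ and $B(\Sigma):=(\kappa/\Upsilon')(\Sigma)$. These maps are smooth, and bounded with all their derivatives. Moreover,
\begin{equation}\label{UB}
 \nabla U(\Sigma)B(\Sigma)=Q(\Sigma),\qquad|B(\Sigma)e|^2\le C\,Q(\Sigma)e\cdot e,\quad\forall\ e\in\R^N.
\end{equation}
Let $\varphi_n:=\int_{I_n}\theta_s\dd s$. At each point $(t,x)$ we define $\Sigma_{-1}=\Sigma_0:=\Id$ and, for $n\ge0$,
\begin{equation}\label{rec}
 \Sigma_{n+1}:=\Sigma_n+\eta\sym\big(B(\Sigma_{n-1})D^2\varphi_n\big),\qquad
 \zeta_n:=\prod_{i=0}^n\chi(\tr\Sigma_{i-1}-k_i+1),
\end{equation}
$$
 A_n:=\zeta_nB(\Sigma_{n-1}),\qquad X_n:=-\eta A_n\nabla\varphi_n,\qquad E_n:=-\eta A_nD^2\varphi_n,\qquad\Pi_n:=\sum_{i=0}^nE_i .
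$$
We set $\Pi_n:=0$ for $n<0$. The field will be
$$
 X:=\sum_{n=0}^{\bar n}X_n
$$
with $\bar n$ large. No estimate will depend on $\bar n$. The matrix $\Sigma_n$ records how much dilation is still missing at scale $r_n$. Step $n$ acts only in the directions where some is missing, and $\zeta_n$ ends the process when fewer than $k_n$ such directions are left.

We call $x$ \emph{active at step $n$} if $\tr\Sigma_{i-1}(x)>k_i-1+N\delta$ for all $0\le i\le n$. Every point is active at step $0$, and $\zeta_0=1$. At a point which is not active at step $n$, the matrix $A_n$ vanishes together with its derivatives. If $x$ is active at step $n$, we define $a_n(x)\ge0$ by
$$
 a_n(x)^2:=\int_{I_n}\big[P_s(Q\nabla L_s\cdot\nabla L_s)(x)+|\nabla\theta_s(x)|^2\big]\dd s,
$$
where $Q=Q(\Sigma_{n-1}(x))$ is frozen. Otherwise we set $a_n(x):=0$. Let $\alpha_n:=\eta\tilde a_n$. If $x$ is active at step $n$, then \eqref{G1} and \eqref{UB} give
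\begin{equation}\label{an}
 |\nabla\varphi_n(x)|\le r_na_n(x),\qquad
 \big|\nabla_y^m\big(B(\Sigma_{n-1}(x))\nabla\varphi_n(y)\big)\big|\le Cr_n^{1-m}a_n(x)e^{|x-y|^2/s_{n+1}}
\end{equation}
for $m=1,2$. In particular $|\Sigma_{n+1}-\Sigma_n|\le C\eta a_n$ at such a point.

\begin{lemma}\label{lyap}
If $\eta$ is small, then $\sum_n\alpha_n^2\le C\eta$ everywhere. If $x$ is active at step $n$, then:
\begin{enumerate}[{\rm(i)}]
\item $-\delta\,\Id\le\Sigma_i(x)\le(1+\delta)\Id$ and $\vr(B_{r_i}(x))\le e^{C/\eta}K\min\{r_i,r_i^2\}$ for $0\le i\le n+1$;
\item for $y\in\R^N$, $s\in I_n$ and $1\le m\le4$,
$$
 r_n|\nabla L_s(y)|+r_n^{m-2}|\nabla^m\varphi_n(y)|\le C\eta^{-1/2}\big(1+|x-y|/r_n\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We show by induction on $n$ that, at a point active at step $n$,
\begin{equation}\label{Ly}
 U(\Sigma_{n+1})+\eta\theta_{s_{n+1}}+\f\eta8\sum_{i=0}^na_i^2\le N+1 .
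\end{equation}
Let $i\le n$. By induction $U(\Sigma_{i-1})\le N+1$, so the eigenvalues of $\Sigma_{i-1}$ lie in $[-\delta,1+\delta]$. Their sum exceeds $k_i-1+N\delta$, so at least $k_i$ of them are larger than $\delta$. Hence $\tr Q(\Sigma_{i-1})\ge k_i$. Integrating Lemma \ref{mono} over $I_i$, we get
$$
 Q(\Sigma_{i-1}):D^2\varphi_i\le\theta_{s_i}-\theta_{s_{i+1}}-\f14a_i^2 .
$$
By Taylor's formula and \eqref{UB}, with $a_{-1}:=0$,
$$
 U(\Sigma_{i+1})-U(\Sigma_i)\le\eta\,Q(\Sigma_{i-1}):D^2\varphi_i+C\eta^2(a_i^2+a_{i-1}^2).
$$
Summing over $i$ and using $U(\Id)=N$ and $\theta_{s_0}\le1$, we obtain \eqref{Ly} for small $\eta$.

The bounds on $\sum\alpha_n^2$ and on $\Sigma_i$ follow from \eqref{Ly}. So does the bound on the mass, because
$$
 \theta_{r^2}(x)\ge\f1C\log\Big(1+\f{\vr(B_r(x))}{CK\min\{r,r^2\}}\Big).
$$
Together with \eqref{hyp} and \eqref{R0}, this gives $\vr(B_r(x))\le e^{C/\eta}K\min\{r_n,r_n^2\}(r/r_n)^2$ for all $r\ge r_n$. Then \eqref{Jen} yields, for $s\in I_n$,
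$$
 e^{s|b_s(y)|^2/4}\Theta_s(y)\le e^{C/\eta}(1+|x-y|/r_n)^2 .
$$
Take logarithms and multiply by $\vt^2$. Since $\vt^2\log(1/\Theta)\le1$, we get the bound on $\nabla L_s$. The bounds on $\varphi_n$ follow by convolution.
\end{proof}

Summation by parts in \eqref{rec} gives
\begin{equation}\label{abel}
 \Id-\sym\Pi_n=\sum_{i=1}^n(\zeta_{i-1}-\zeta_i)\Sigma_i+\zeta_n\Sigma_{n+1}.
\end{equation}
This is a convex combination, and $\Sigma_i$ has a nonzero coefficient only at points active at step $i-1$. Therefore
\begin{equation}\label{Pi}
 -\delta\,\Id\le\sym\Pi_n\le(1+\delta)\Id\qquad\text{on }\R^N .
\end{equation}
We shall use several times the following fact, which is immediate by induction:
\begin{equation}\label{grow}
 y_{-1}=y_0=0,\quad y_{i+1}\le y_i+y_{i-1}+p_{i+1},\quad p_{i+1}\ge4p_i\ge0\quad\Longrightarrow\quad y_i\le2p_i .
\end{equation}

\begin{lemma}\label{osc}
For all $x,y\in\R^N$ and $n\ge0$,
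$$
 |A_n(y)-A_n(x)|+|\Pi_{n-2}(y)-\Pi_{n-2}(x)|\le C\omega_n,\qquad\omega_n:=\alpha_n(x)\f{|x-y|}{r_n}e^{|x-y|^2/s_{n-1}} .
$$
In particular $|\nabla A_n|\le C\alpha_n/r_n$ and $DX=\Pi_{\bar n}+O(\eta)$.
\end{lemma}

\begin{proof}
Note that $\omega_{n+1}\ge16\omega_n$. Put $\ell_i:=|x-y|/r_i$ and $\sigma_i:=|\Sigma_i(y)-\Sigma_i(x)|$. Assume first that $x$ is active at step $n$. By \eqref{rec}, \eqref{an} and Lemma \ref{lyap}(ii),
$$
 \sigma_{i+1}\le\sigma_i+C\sqrt\eta\,(1+\ell_i)\sigma_{i-1}+C\alpha_i(x)\ell_ie^{\ell_{i+1}^2},\qquad0\le i\le n .
$$
Applying \eqref{grow} to $\sigma_ie^{-\ell_i^2}$, we find $\sigma_i\le C\omega_{i+1}$ for $i\le n+1$. Hence
\begin{equation}\label{zeta}
 |\zeta_m(y)-\zeta_m(x)|+|A_m(y)-A_m(x)|\le C\omega_m,\qquad m\le n+1,
\end{equation}
and
$$
 |E_n(y)-E_n(x)|\le C(1+\ell_n)\omega_n+C\alpha_n(x)\ell_ne^{\ell_{n+1}^2}\le C\omega_{n+2}.
$$
If $x$ is not active at step $n$, let $m\le n$ be the first step at which it is not active. Then $\zeta_m(x)=0$ and $A_n(x)=E_n(x)=0$. By \eqref{zeta},
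$$
 |A_n(y)|+|E_n(y)|\le C\zeta_n(y)\le C\zeta_m(y)\le C\omega_n .
$$
Summing the bounds for $E_i$ over $i\le n-2$ proves the main estimate. Finally, $|DX_n-E_n|\le C\alpha_n^2$ by \eqref{an}.
\end{proof}

The delay of one step in \eqref{rec} is what makes $\omega_n$ square integrable against $G_s(x-y)\dd y$ for $s\le s_n$.

\subsection{The virial inequality}

The errors caused by $\Delta X$ and $\partial_tX$ contain terms which are only of order $\eta$ at each scale. The next lemma allows us to sum them.

\begin{lemma}\label{canc}
Let $w\in L^2(\vr\dd x)$. Let $\Xi_s$ be matrix fields with $|\Xi_s|\le\vt f_s$, where $F^2:=\int_0^\infty\!\int\vr_sf_s^2<\infty$. Put $Z_s:=\vr_s^{-1}\dv(\vr_s\Xi_s)$, and assume that $\Xi_s$ and $Z_s$ are smooth with polynomial growth. Then
$$
 \Big|\sum_{n=0}^{\bar n}\int_{I_n}\int\vr\,w\cdot A_nP_sZ_s\dd x\dd s\Big|\le CF\|w\|_\vr .
$$
\end{lemma}

\begin{proof}
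After an integration by parts, the inner integral equals
$$
 -\iint\vr(x)w(x)\cdot A_n(x)\,\Xi_s(y)\Big(\f{x-y}s-b_s(y)\Big)G_s(x-y)\dd y\dd x .
$$
If $A_n(x)$ is replaced by $A_n(y)$, this becomes $-\int\vr_s(A_n\Xi_s):Dw_s$, by \eqref{Dw}. By Lemma \ref{sq}, these terms contribute at most $CF\|w\|_\vr$ in total.

In the error made by this replacement, one of the points $x,y$ is active at step $n$. So Lemma \ref{lyap}(ii) bounds $\vt|b_s|=|\nabla L_s|$ at $y$. By Lemma \ref{osc}, the error is at most
$$
 C\eta^{-1/2}r_n^{-1}\int\vr|w|\,\alpha_n\big(P_sf_s^2\big)^{1/2}\dd x .
$$
Integrate over $I_n$ and sum over $n$. The Cauchy--Schwarz inequality, $\sum\alpha_n^2\le C\eta$ and $\int\vr P_sf_s^2=\int\vr_sf_s^2$ give the bound $CF\|w\|_\vr$ again.
\end{proof}

\begin{lemma}\label{lap}
We have $\big|\int\vr\,b\cdot\Delta X\big|\le C\sqrt\eta\,\|b\|_\vr^2$, and $|\nabla^2X_n|\le C\sqrt\eta/r_n$ for all $n$.
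\end{lemma}

\begin{proof}
Let $e_n:=(\int_{I_n}P_s\xi_s^2\dd s)^{1/2}$. Then $\sum\|e_n\|_\vr^2\le C\|b\|_\vr^2$ by Lemma \ref{sq}. By \eqref{G1} and \eqref{gh}, $|\nabla^m\varphi_n|\le Cr_n^{3-m}e_n$ for $m=2,3,4$.

Fix a point active at step $n$, and put $p_i:=\min\{r_i^{-2},\tilde e_i/r_i\}$, so that $p_{i+1}\ge16p_i$. Using also Lemma \ref{lyap}(ii), we have, for $i\le n$,
$$
 \eta|D^2\varphi_i|\le C\sqrt\eta,\qquad\eta^2|\nabla^3\varphi_i|^2+\eta|\nabla^4\varphi_i|\le Cp_i .
$$
Differentiating \eqref{rec} once and twice, we obtain
\begin{align*}
 |\nabla\Sigma_{i+1}|&\le|\nabla\Sigma_i|+|\nabla\Sigma_{i-1}|+C\sqrt{p_i},\\
 |\nabla^2\Sigma_{i+1}|&\le|\nabla^2\Sigma_i|+|\nabla^2\Sigma_{i-1}|+C|\nabla\Sigma_{i-1}|^2+Cp_i .
\end{align*}
By \eqref{grow}, $|\nabla\Sigma_i|^2+|\nabla^2\Sigma_i|\le Cp_i$, and so $|\nabla^2A_n|\le Cp_n$. With Lemmas \ref{lyap} and \ref{osc}, this gives the bound on $\nabla^2X_n$. With \eqref{an}, it also gives
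$$
 \Delta X_n=-\eta A_n\int_{I_n}P_s\nabla\Delta L_s\dd s+O(\alpha_n\tilde e_n).
$$
Now
$$
 \nabla\Delta L=\vr_s^{-1}\dv(\vr_s\Delta L\,\Id)-\f{\Delta L}\vt\nabla L .
$$
The first term is handled by Lemma \ref{canc} with $f_s=C\xi_s$, and it contributes $O(\eta\|b\|_\vr^2)$ to $\int\vr\,b\cdot\Delta X$. By \eqref{UB}, the second adds $O(\eta a_ne_n)$ to $\Delta X_n$. We conclude because $\|\sum\alpha_n\tilde e_n\|_\vr\le C\sqrt\eta\,\|b\|_\vr$.
\end{proof}

\begin{lemma}\label{time}
We have $\int\vr\,v\cdot(DX\,v+\partial_tX)\le(1+\delta+C\sqrt\eta)\|v\|_\vr^2$.
\end{lemma}

\begin{proof}
Let $W_s$ be a standard Brownian motion in $\R^N$. Let $\mathbb E$ denote integration with respect to the $\sigma$-finite product of $\vr(x)\dd x$ and Wiener measure. Put $Y_s:=x+W_s$, and let $\mathcal F_s$ be generated by $(Y_{s'})_{s'\ge s}$. Then $v_s(Y_s)$ is the conditional expectation of $v(x)$ given $\mathcal F_s$, so it is a reverse martingale. Its average over the Brownian motion, at fixed $x$, is $P_sv_s(x)$. Let $\bar v_n:=P_{s_n}v_{s_n}$ and
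$$
 d_n:=\Big(|\bar v_{n+1}-\bar v_n|^2+\int_{I_n}\big(P_s|Dv_s|^2+s^{-1}|P_sv_s-\bar v_n|^2\big)\dd s\Big)^{1/2}.
$$
Lemma \ref{sq}, the orthogonality of martingale increments, and the inequalities of Jensen and Doob give
\begin{equation}\label{dn}
 \sum_n\|d_n\|_\vr^2+\big\|\sup_n|\bar v_n|\big\|_\vr^2\le C\|v\|_\vr^2 .
\end{equation}

\emph{Step 1. The time derivative of $A_n$.} Fix $x$ active at step $n$. Let $\mathsf D:=\partial_t+\bar v\cdot\nabla$, where $\bar v:=\bar v_n(x)$ is frozen. By \eqref{cons},
\begin{equation}\label{Lt}
 \partial_tL_s=-\vt\dv v_s-v_s\cdot\nabla L_s .
\end{equation}
Hence $|\mathsf DL_s|\le C|Dv_s|+|v_s-\bar v||\nabla L_s|$. By Lemma \ref{lyap}(ii) and \eqref{G2}, for $i\le n$,
$$
 \eta|D^2\mathsf D\varphi_i(x)|\le Cr_i^{-1}\sum_{l=i}^nd_l(x)\le C2^{n-i}r_i^{-1}\tilde d_n(x).
$$
Apply $\mathsf D$ to \eqref{rec} and use \eqref{grow}. We find $|\mathsf D\Sigma_i|\le C2^{n-i}r_i^{-1}\tilde d_n$ for $i\le n$, and so $|\mathsf DA_n|\le C\tilde d_n/r_n$. With Lemma \ref{osc} and \eqref{an}, this gives
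\begin{equation}\label{At}
 \eta|\partial_tA_n||\nabla\varphi_n|\le C\big(\alpha_n\tilde d_n+\alpha_n^2|\bar v_n|\big).
\end{equation}

\emph{Step 2. The time derivative of $\nabla\varphi_n$.} By \eqref{Lt},
$$
 -\nabla\partial_tL_s=D^2L_s\,\bar v+D^2L_s(v_s-\bar v)+Z_s,\qquad Z_s:=\nabla(\vt\dv v_s)+(Dv_s)^T\nabla L_s .
$$
For the middle term, write $A_n(x)D^2L_s=D(A_n(x)\nabla L_s)$ and integrate by parts once. By \eqref{UB} and \eqref{G2},
$$
 \Big|A_n(x)\int_{I_n}P_s\big(D^2L_s(v_s-\bar v)\big)(x)\dd s\Big|\le Ca_n(x)d_n(x).
$$
For the last term, \eqref{gh} gives $\nabla(\vr_sg)=\vt\nabla\vr_s$, and therefore
$$
 \vr_sZ_s=\dv(\vr_s\Xi_s),\qquad\Xi_s:=h\,(\dv v_s)\Id+g\,(Dv_s)^T .
$$
So Lemma \ref{canc} applies with $f_s=C|Dv_s|$. Together with \eqref{At}, we have shown that
$$
 \partial_tX_n=-E_n\bar v_n+\eta A_n\int_{I_n}P_sZ_s\dd s+O\big(\alpha_n\tilde d_n+\alpha_n^2|\bar v_n|\big).
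$$
Using \eqref{dn} and $DX=\Pi_{\bar n}+O(\eta)$, we obtain
\begin{equation}\label{tr}
 \int\vr\,v\cdot(DX\,v+\partial_tX)=\sum_{n=0}^{\bar n}\int\vr\,v\cdot E_n(v-\bar v_n)+O(\sqrt\eta)\|v\|_\vr^2 .
\end{equation}

\emph{Step 3. The transport term.} Put $V_n:=v_{s_n}(Y_{s_n})$ for $n\le\bar n$, $V_{\bar n+1}:=v(x)$ and $\Delta_n:=V_{n+1}-V_n$. Then $\sum\mathbb E|\Delta_n|^2\le\|v\|_\vr^2$. The sum in \eqref{tr} equals
$$
 \sum_{n=0}^{\bar n}\mathbb E\big[v\cdot E_n(x)(v-V_n)\big]=\sum_{n=0}^{\bar n}\mathbb E\big[v\cdot\Pi_n(x)\Delta_n\big].
$$
By Lemma \ref{osc} and $|E_n|\le C\eta a_n$, the average of $|\Pi_n(x)-\Pi_{n-2}(Y_{s_n})|^2$ at fixed $x$ is at most $C\alpha_n(x)^2$. So we may replace $\Pi_n(x)$ by $\Pi_{n-2}(Y_{s_n})$, with total error $O(\sqrt\eta)\|v\|_\vr^2$. The new matrix is $\mathcal F_{s_n}$-measurable. By the martingale property and \eqref{Pi},
$$
 \mathbb E\big[v\cdot\Pi_{n-2}(Y_{s_n})\Delta_n\big]=\mathbb E\big[\Delta_n\cdot\Pi_{n-2}(Y_{s_n})\Delta_n\big]\le(1+\delta)\mathbb E|\Delta_n|^2 .
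$$
Summing over $n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{field}]
Choose $\delta$ small in terms of $N$ and $\eps$, and then $\eta$ small in terms of $\delta$. Choose $K$ with $32^2e^{C/\eta}K<\eps$, where $C$ is the constant of Lemma \ref{lyap}(i), and then $R_0$ as in \eqref{R0}. The set $\psi(I)$ is compact in $L^{2^*}$. By H\"older's inequality, there is $\bar n\ge n_1$ such that $\vr(B_r(x))<\eps r^2$ for all $t\in I$, $x\in\R^N$ and $r\le r_{\bar n}$.

We have $\vr\in\mathcal C(I,L^{N/(N-2)})$ and $j\in\mathcal C(I,L^{N/(N-1)})$, and both exponents are at most $N$. Hence $\vr_s$, $\varphi_n$ and $X$ belong to $\mathcal C^1(I,W^{m,N})$ for every $m$.

(i) We have $|X_n|\le Cr_n$ by \eqref{an}. Also $|\nabla\theta_s|\le Cs^{-1/2}P_{2s}\Theta_s$, which gives $|X_n|\le CR_0K^{-1}r_n^{N-1}P_{3s_n}\vr$.

(ii) Property (a) follows from \eqref{Pi} and Lemma \ref{osc}. If $\zeta_{i-1}(x)>\zeta_i(x)$, then $\tr\Sigma_{i-1}(x)<k_i-1+2N\delta$, and hence
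\begin{equation}\label{stop}
 \tr\Sigma_i(x)\le k_i-1+2N\delta+C\sqrt\eta .
\end{equation}
Suppose that $\vr(B_r(x))\ge\eps r^2$. By \eqref{hyp}, \eqref{R0} and the choice of $\bar n$, we have $r_{n+1}<r\le r_n$ for some $0\le n<\bar n$. By Lemma \ref{lyap}(i) and the choice of $K$, $x$ is not active at step $n$. Thus $\zeta_{\bar n}(x)=0$, and \eqref{abel} and \eqref{stop} give $\tr\Sigma(x)\le1+\eps$. By Lemma \ref{lap}, $|\nabla\Sigma(x)|\le C\sqrt\eta\sum_{i<n}r_i^{-1}\le\eps/r$. This proves (b).

If $\vr(B_1(x))\ge\eps$, then $x$ is not active at step $n_1-1$, again by Lemma \ref{lyap}(i). So only indices with $k_i=1$ occur in \eqref{abel}, and (c) follows from \eqref{stop}.

(iii) By \eqref{cons},
$$
 \f{\mathrm d}{\mathrm dt}\int X\cdot j=\int\vr\big[v\cdot(DX\,v+\partial_tX)+b\cdot DX\,b+b\cdot\Delta X\big]-\f4N\int\dv X\,\big(|\psi|^{2^*}+\mu\gamma_q|\psi|^q\big).
$$
It remains to apply Lemmas \ref{lap} and \ref{time}, and to note that $\vr\,b\otimes b=4\nabla|\psi|\otimes\nabla|\psi|$.
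\end{proof}

\section{Blow-up for the mixed problem with prescribed mass}

In this section we show that $\cV$ is negative below the mountain pass level, and we prove Theorem \ref{T1}. For later use we also allow $\mu=0$. In that case $\cS_c$ is replaced by $\cD(\R^N)\setminus\{0\}$, $\rho_0:=\f12\cS^{N/2}$, and the mountain pass level is $\f1N\cS^{N/2}$. In all cases we write $M$ for this level and put $D_*:=\cS^{N/2}$.

\subsection{The geometry of the constrained functional}

Let $\cT\subset\R^3$ be the closure of the set of triples
$$
 z=(H,\beta,D)=\Big(\|\nabla u\|_2^2,\ \f\mu q\|u\|_q^q,\ \|u\|_{2^*}^{2^*}\Big),\qquad u\in\cS_c .
$$
With $\tau:=1-q\gamma_q/2$ and $p:=\f N{N-2}$, we write
$$
 \Phi(z)=\f H2-\beta-\f D{2^*},\qquad\cP(z)=H-2(1-\tau)\beta-D,\qquad\lambda\star z:=(\lambda H,\lambda^{1-\tau}\beta,\lambda^pD).
$$
The set $\cT$ is invariant under $\lambda\star$, which corresponds to the dilations preserving the mass. It contains the triples of functions of mass less than $c$, as one sees by adding a widely spread function. Adding instead a highly concentrated function, whose $L^2$ and $L^q$ norms are negligible, shows that
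\begin{equation}\label{add}
 z\in\cT,\quad d\ge0,\quad\cS d^{2/2^*}\le h\quad\Longrightarrow\quad z+(h,0,d)\in\cT .
\end{equation}

In case (A1) we have $0<\tau<1$. Put $\nu:=\f{N-2}2$. At $(c_0,\rho_0)$ the function \eqref{c0} and its derivative vanish. Hence the two terms subtracted in it equal $\f1{2(1+\nu\tau)}$ and $\f{\nu\tau}{2(1+\nu\tau)}$. It follows that
\begin{equation}\label{A1}
 \rho_0=\Big(1-\f{1-\tau}{1+\nu\tau}\Big)^\nu D_*,\qquad
 \beta\le\Big(\f c{c_0}\Big)^{q(1-\gamma_q)/2}\f{\rho_0^\tau H^{1-\tau}}{2(1+\nu\tau)}\quad\text{on }\cT .
\end{equation}
When $H=\rho_0$, Sobolev's inequality gives $D\le\big(1-\f{1-\tau}{1+\nu\tau}\big)\rho_0$. Since $c<c_0$, we obtain
\begin{equation}\label{bar}
 \cP(z)>0\quad\text{if }z\in\cT\text{ and }H=\rho_0 .
\end{equation}
In the other cases \eqref{bar} holds by the choice of $\rho_0$. Let
$$
 \cT^+:=\{z\in\cT:H\le\rho_0\},\qquad\cT^-:=\{z\in\cT:H\ge\rho_0,\ \cP(z)\le0\},\qquad m:=\inf_{\cT^+}\Phi .
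$$

\begin{lemma}\label{geo}
\begin{enumerate}[{\rm(i)}]
\item $\Phi-\f12\cP\ge M$ on $\cT^-$.
\item Every continuous path in $\cT$ from $\cT^+$ to $\cT^-$ contains a point where $\Phi\ge M$.
\item $M\le m+\f1ND_*$.
\item If $z\in\cT\setminus\cT^-$, then $\Phi(\lambda\star z)\ge m$ for $0<\lambda\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi(\lambda):=\Phi(\lambda\star z)$. Then $\phi'(\lambda)=\cP(\lambda\star z)/(2\lambda)$ is a concave function of $\log\lambda$. By \eqref{bar}, it is positive at $\lambda=\rho_0/H$.

(i) If $z\in\cT^-$, then $\phi'$ has a zero $\lambda_1\in(\rho_0/H,1]$ and is strictly decreasing beyond it. If $z$ is the triple of a function, we get
$$
 M\le\phi(\lambda_1)\le\phi(1)-(1-\lambda_1)\phi'(1)\le\phi(1)-\phi'(1),
$$
which is the claim. In general, for $\lambda>1$ the point $\lambda\star z$ satisfies $H>\rho_0$ and $\cP<0$. So it is a limit of triples of functions which lie in $\cT^-$. Pass to the limit and let $\lambda\to1$.

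(ii) By \eqref{bar}, $\cP$ vanishes somewhere after the last point of the path with $H=\rho_0$. Apply (i) there.

(iii) For $z\in\cT^+$, apply (ii) to the path $z+\lambda\star(D_*,0,D_*)$, $\lambda\ge0$. It lies in $\cT$ by \eqref{add}, it enters $\cT^-$, and $\Phi\le\Phi(z)+\f1ND_*$ along it.

(iv) This is clear for $\lambda H\le\rho_0$. If $H>\rho_0$, then $\phi'(1)>0$, so $\phi'>0$ on $[\rho_0/H,1]$.
\end{proof}

By Lemma \ref{geo}(i), condition \eqref{B} implies $\cP_\mu(u_0)\le2(\Phi_\mu(u_0)-M)<0$. Together with \eqref{bar} and continuity, this shows that \eqref{B} is preserved by the flow.

\subsection{Negativity of the adapted virial}

We recall the profile decomposition of G\'erard \cite{Ge}. Let $\{w_k\}$ be bounded in $\cD(\R^N)$. Along a subsequence, there are at most countably many $\phi^l\in\cD(\R^N)\setminus\{0\}$, scales $r_k^l>0$ and points $x_k^l\in\R^N$ with the following properties.
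\begin{itemize}
\item $(r_k^l)^{(N-2)/2}w_k(x_k^l+r_k^l\,\cdot)\rightharpoonup\phi^l$.
\item $|\log(r_k^l/r_k^{l'})|+|x_k^l-x_k^{l'}|/r_k^l\to\infty$ for $l\ne l'$.
\item With $\phi_k^l:=(r_k^l)^{-(N-2)/2}\phi^l((\cdot-x_k^l)/r_k^l)$, we have $\limsup_k\|w_k-\sum_{l\le J}\phi_k^l\|_{2^*}\to0$ as $J\to\infty$.
\end{itemize}
Moreover, if $H_l:=\|\nabla\phi^l\|_2^2$ and $D_l:=\|\phi^l\|_{2^*}^{2^*}$, then $\sum H_l\le\liminf\|\nabla w_k\|_2^2$ and $\sum D_l=\lim\|w_k\|_{2^*}^{2^*}$.

\begin{lemma}\label{coer}
For every $E<M$ there is $\eps\in(0,1)$ with the following property. If $u\in\cS_c$ satisfies \eqref{B} and $\Phi_\mu(u)\le E$, and if $\Sigma$ is $\eps$-adapted to $u$, then
$$
 \cV(u,\Sigma)\le-\eps\|\nabla u\|_2^2 .
$$
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for some $u_k$ and $\Sigma_k$ with $\eps_k\to0$. Let $z_k=(H^k,\beta^k,D^k)$ be the triple of $u_k$.

\emph{Step 1. The sequence $\{z_k\}$ is bounded.} Let $\Omega_k$ be the set of $x$ such that $\int_{B_r(x)}|u_k|^2<\eps_kr^2$ for all $r>0$. We argue as in Hedberg \cite{He}. If $\mathsf M$ is the Hardy--Littlewood maximal operator, then for almost every $x\in\Omega_k$ and all $r>0$,
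$$
 |u_k(x)|\le Cr\,\mathsf M|\nabla u_k|(x)+C\sqrt{\eps_k}\,r^{-(N-2)/2}.
$$
Optimizing in $r$ gives $\int_{\Omega_k}|u_k|^{2^*}\le C\eps_k^{2/(N-2)}H^k$. By (a) and (b) of Definition \ref{adapt},
$$
 -\eps_kH^k<\cV(u_k,\Sigma_k)\le(1+o(1))H^k-\Big(\f{N-1}N-o(1)\Big)D^k+o(1)\beta^k .
$$
On the other hand, $H^k\le2E+2\beta^k+\f{N-2}ND^k$, and $\beta^k\le C(D^k)^{(q-2)/(2^*-2)}$ by H\"older's inequality. So $\{z_k\}$ is bounded. We may assume that $z_k\to z=(H,\beta,D)\in\cT^-$, with $\Phi(z)\le E$.

\emph{Step 2. The limit of $\cV$.} Apply the profile decomposition to $w_k:=|u_k|$. If $\mu>0$, the mass bound allows us to assume that either $r_k^l\equiv1$ or $r_k^l\to0$. We let $\mathcal B$ be the set of indices of the second kind. If $\mu=0$, we let $\mathcal B$ be the set of all indices.

Fix $l$ and a large $L$. For large $k$, the hypothesis of (b) holds with $r=2Lr_k^l$ at every point of $B_{Lr_k^l}(x_k^l)$. So, along a subsequence, $\Sigma_k(x_k^l+r_k^l\,\cdot)$ converges locally uniformly to a constant matrix $\Sigma^l$, with $\Sigma^l\ge0$ and $\tr\Sigma^l\le1$. By (c), $\Sigma^l=0$ for $l\notin\mathcal B$. It follows that
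$$
 \int\tr\Sigma_k\,w_k^{2^*}\to\sum_{l\in\mathcal B}\tr\Sigma^l\,D_l,\qquad
 \liminf_{k\to\infty}\int\Sigma_k\nabla w_k\cdot\nabla w_k\ge\sum_{l\in\mathcal B}\int\Sigma^l\nabla\phi^l\cdot\nabla\phi^l .
$$
The second relation is Bessel's inequality for the nonnegative forms given by $\Sigma_k+\eps_k\Id$. Indeed, $\int|\nabla\phi_k^l||\nabla\phi_k^{l'}|\to0$ for $l\ne l'$.

If $\mu>0$, we also have $\int\tr\Sigma_k\,w_k^q\to0$. To see this, tile $\R^N$ by cubes of diameter less than $1$. On the cubes of mass at least $\eps_k$ we have $|\tr\Sigma_k|\le N\eps_k$. On each other cube, $\int w_k^{\bar q}\le C\eps_k^{2/N}\int(w_k^2+|\nabla w_k|^2)$. So $w_k\to0$ in $L^q$ on the union of the other cubes, by interpolation.

We conclude that
$$
 0\le\cP(z)+\sum_{l\in\mathcal B}\Big(\f{\tr\Sigma^l}ND_l-\int\Sigma^l\nabla\phi^l\cdot\nabla\phi^l\Big).
$$
The right side is affine in each $\Sigma^l$. Passing to extreme points, we may assume that each $\Sigma^l$ is either $0$ or $e_l\otimes e_l$ with $|e_l|=1$. Put $(T_l,p_l):=(0,p)$ in the first case, and $(T_l,p_l):=(\|\partial_{e_l}\phi^l\|_2^2,\f{N-1}{N-2})$ in the second. Then
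\begin{equation}\label{lim}
 0\le\cP(z)+\sum_{l\in\mathcal B}\Big(\f{\tr\Sigma^l}ND_l-T_l\Big).
\end{equation}

\emph{Step 3. One bubble lies beyond $W$.} Let $H'':=\sum_{\mathcal B}H_l$, $D'':=\sum_{\mathcal B}D_l$ and
$$
 z'=(H',\beta,D'):=z-(H'',0,D'').
$$
We claim that $z'\in\cT$. If $\mu=0$, this is clear since $D'=0$. If $\mu>0$, let $F_T$ be the Fourier projection onto $[-T,T]^N$, which is bounded on $L^{2^*}$ uniformly in $T$. Then $F_Tw_k$ has mass at most $c$. The sequence $w_k-F_Tw_k$ has the same concentrating profiles as $w_k$, so $\limsup_k\|\nabla F_Tw_k\|_2^2\le H'$. As $k\to\infty$ and then $T\to\infty$, we have $\f\mu q\|F_Tw_k\|_q^q\to\beta$ and $\|F_Tw_k\|_{2^*}^{2^*}\to\sum_{l\notin\mathcal B}D_l=D'$. The claim follows from \eqref{add} with $d=0$.

By \eqref{lim},
$$
 0\le\cP(z)+\f{D''}N=2\Phi(z)-\big(2\Phi(z')-\cP(z')\big)-\f{D''}N .
$$
Since $\Phi(z)<M$, Lemma \ref{geo}(i) shows that $z'\notin\cT^-$.

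Assume that $D_l<D_*$ for all $l\in\mathcal B$. Sobolev's inequality gives $H_l\ge D_l$, so $H''\ge D''$. Then $\cP(z')\le\cP(z)\le0$, and therefore $z'\in\cT^+$. The path $z'+\lambda\star(H'',0,D'')$, $0\le\lambda\le1$, lies in $\cT$ by \eqref{add} and joins $z'$ to $z$. The function $\Phi$ is nondecreasing along it, which contradicts Lemma \ref{geo}(ii). Hence $\max_{\mathcal B}D_l\ge D_*$.

\emph{Step 4. Partial dilations.} Dilate each $\phi^l$, $l\in\mathcal B$, in the directions of $\ker\Sigma^l$, with the normalization which preserves $L^2$ norms. This gives functions $\phi^l_\lambda$ with
$$
 \|\nabla\phi_\lambda^l\|_2^2=T_l+\lambda(H_l-T_l),\qquad\|\phi_\lambda^l\|_{2^*}^{2^*}=\lambda^{p_l}D_l .
$$
For $0<\lambda\le1$, let
$$
 \Psi(\lambda):=\Phi(\lambda\star z')+\sum_{l\in\mathcal B}\Phi_0(\phi^l_\lambda).
$$
Then $\Psi(1)=\Phi(z)<M$, and \eqref{lim} says exactly that $\Psi'(1)\ge0$.

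Choose $\lambda_0\in(0,1]$ with $\max_{\mathcal B}\lambda_0^{p_l}D_l=D_*$. By Sobolev's inequality, $\Phi_0(\phi)\ge\f1N\|\phi\|_{2^*}^{2^*}$ whenever $\|\phi\|_{2^*}^{2^*}\le D_*$. So Lemma \ref{geo}(iv) and (iii) give
$$
 \Psi(\lambda_0)\ge m+\f{D_*}N\ge M>\Psi(1).
$$
Thus $\Psi'$ is negative somewhere in $(\lambda_0,1)$. Hence there is $\lambda\in(\lambda_0,1]$ with $\Psi'(\lambda)=0$ and $\Psi''(\lambda)\ge0$. At this point put
$$
 \hat\beta:=\lambda^{1-\tau}\beta,\qquad Z:=\f1{2^*}\Big(p\lambda^pD'+\sum_{l\in\mathcal B}p_l\lambda^{p_l}D_l\Big)\ge\f{N-1}{2N}D_* .
$$
All the exponents $p,p_l$ are at least $1+\f1{N-2}$. So the two conditions on $\Psi$ imply
\begin{equation}\label{two}
 \lambda H'\le2(1-\tau)\hat\beta+2Z,\qquad Z\le(N-2)\tau(1-\tau)\hat\beta .
\end{equation}
If $\mu=0$ or $q\ge\bar q$, then $\hat\beta=0$ or $\tau\le0$, and the second inequality is impossible.

In case (A1), put $h:=2(1-\tau)(1+2\nu\tau)\hat\beta$. By \eqref{two}, $\lambda H'\le h$ and $Z\le\f{\nu\tau}{1+2\nu\tau}h$. Applying \eqref{A1} to $\lambda\star z'$, we get
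$$
 h\le(1-\tau)\Big(1+\f{\nu\tau}{1+\nu\tau}\Big)\rho_0^\tau h^{1-\tau}.
$$
Using the value of $\rho_0$ and $\log(1+t)\le t$, we find
$$
 \log\f h{D_*}\le-1+\f\nu{1+\nu\tau}-\f{\nu(1-\tau)}{1+\nu\tau}=-\f1{1+\nu\tau}<0 .
$$
Therefore $Z<\f{N-2}{2(N-1)}D_*<\f{N-1}{2N}D_*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $\eps$ from Lemma \ref{coer}, and let $I\subset I_{\max}$ be a compact interval. Condition \eqref{hyp} holds because the total mass is $c$. Let $X$ be given by Theorem \ref{field}, and put $\mathcal J(t):=\int X\cdot j$. Since \eqref{B} is preserved by the flow, Lemma \ref{coer} gives
\begin{equation}\label{J}
 \mathcal J'(t)\le-3\eps\|\nabla\psi(t)\|_2^2,\qquad t\in I .
\end{equation}
By Theorem \ref{field}(i), $|\mathcal J|\le4C_0R_0\sqrt c\,\|\nabla\psi\|_2$. Also $\|\nabla\psi\|_2^2>\rho_0$. Hence $\mathcal J'\le-\gamma(1+\mathcal J^2)$ for some $\gamma=\gamma(N,q,\mu,c,E)>0$. It follows that $|I|\le\pi/\gamma$. Since $I$ is arbitrary, $|I_{\max}|\le\pi/\gamma$.
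\end{proof}

\section{Blow-up for the pure critical problem with infinite mass}

In this section $\mu=0$. Since $\cP_0(u)=2^*\Phi_0(u)-\f2{N-2}\|\nabla u\|_2^2$, condition \eqref{KM} implies \eqref{B}. We fix $E\in[\Phi_0(u_0),\Phi_0(W))$ and take $\eps$ from Lemma \ref{coer}. Put
$$
 H(t):=\|\nabla\psi(t)\|_2^2,\qquad Y(t):=\int_0^tH(t')\dd t' .
$$
The new difficulty is that the solution can gather unlimited mass from infinity. We control this through the kinetic energy needed to move mass.

\begin{lemma}\label{inf}
For $C_1>0$ there are $R_0$ and $C$, depending only on $N,E,C_1$, with the following property. Let $\psi$ be a solution on $[0,T]$ satisfying \eqref{B} and $\Phi_0(\psi)\le E$. Assume that $\psi(0)=u'+u''$ and that, for some $R\ge R_0$,
$$
 \|u''\|_2\le1,\qquad\|u'\|_\infty^2\le C_1R^{-N},\qquad\|u'\|_{2^*}\le R_0^{-1},\qquad TY(T)\le R^2 .
$$
Then $Y(T)\le C\big(\sqrt{H(0)}+\sqrt{H(T)}\big)$.
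\end{lemma}

\begin{proof}
Let $\chi$ be Lipschitz with compact support. By \eqref{cons}, $\big|\f{\mathrm d}{\mathrm dt}\|\chi\psi\|_2\big|\le2\|\nabla\chi\|_\infty\sqrt H$. Hence, for a bounded set $A$ with $d$-neighbourhood $A_d$, and for all $t\in[0,T]$,
\begin{equation}\label{move}
 \vr(A)\le12\Big(1+\int_{A_d}|u'|^2+\f{R^2}{d^2}\Big).
\end{equation}
Take $A=B_r(x)$ and $d=\max\{r,R\}$. Use the $L^\infty$ bound on $u'$ if $r\le R$, and the $L^{2^*}$ bound if $r>R$. We obtain \eqref{hyp} with a constant $c=c(N,C_1)$ which does not depend on $R_0$. Let $R_0$ and $X$ be given by Theorem \ref{field} for $\eps$ and this $c$. Then \eqref{J} holds, and $|\mathcal J|\le2\|X\|_\vr\sqrt H$. So it suffices to prove that $\|X\|_\vr\le C$ on $[0,T]$.

Fix $t$ and $0<r\le R_0$. Tile $\R^N$ by cubes $Q$ of side $r$, and put $m_Q:=\vr(Q)\le C$. Let $\omega(y):=\min\{y,y^{1/4}\}$. We claim that
\begin{equation}\label{cubes}
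 \sum_Qm_Q\,\omega(m_Q/r^2)^2\le Cr^{-4/3}.
\end{equation}
Call $Q$ light if $m_Q\le24\int_{3Q}|u'|^2$, and heavy otherwise. For a light cube, $m_Q/r^2\le C\|u'\|_{L^{2^*}(3Q)}^2$. Since $2^*\le6$, the light cubes contribute at most $r^2\sum(m_Q/r^2)^3\le Cr^2$ to \eqref{cubes}.

Applying \eqref{move} with $d=r$ to finite unions of heavy cubes, we see that their total mass is at most $CR^2/r^2$. Next, for $0<y\le C$, the heavy cubes with $m_Q\ge y$ have total mass at most $Cy^{-2/N}$. Indeed, put $d:=\sigma y^{1/N}R$ with $\sigma=\sigma(N,C_1)$ small. If $d\le r$, this follows from the previous bound. If $d>r$, let $A$ be a union of $n$ such cubes. Then
$$
 \int_{A_d}|u'|^2\le n(3d)^NC_1R^{-N}\le\f{ny}{24}\le\f{\vr(A)}{24},
$$
and \eqref{move} gives the assertion. Summing over dyadic $y\le C$, the heavy cubes contribute at most $C\sum_yy^{-2/3}\omega(y/r^2)^2\le Cr^{-4/3}$. This proves \eqref{cubes}.

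The function $\omega$ is increasing and subadditive, and $\omega(ay)\le a^{1/4}\omega(y)$ for $0\le a\le1$. So, on the cube $Q$,
$$
 \min\{1,r^{N-2}P_{3r^2}\vr\}\le C\sum_{k\in\mathbb Z^N}e^{-|k|}\omega(m_{Q+rk}/r^2).
$$
For each $k$, monotonicity gives $\sum_Qm_Q\,\omega(m_{Q+rk}/r^2)^2\le2\sum_Qm_Q\,\omega(m_Q/r^2)^2$. By \eqref{cubes} and Theorem \ref{field}(i), $\|X\|_\vr\le C\sum_nr_n^{1/3}\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The equation, the energy and $H$ are invariant under
\begin{equation}\label{sc}
 \psi\mapsto L^{(N-2)/2}\psi(L^2t,Lx),
\end{equation}
which divides the mass by $L^2$. If $u_0\in L^2$, we rescale to mass $1$ and repeat the proof of Theorem \ref{T1}. This gives $|I_{\max}|\le C(N,E)\|u_0\|_2^2$.

Now let $u_0\in\cD(\R^N)$. By time reversal, it suffices to show that $\psi$ cannot exist for all $t\ge0$. Suppose that it does. With the unitary Fourier transform, define
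$$
 e(R):=\int\min\Big\{R|\xi|,\f1{R|\xi|}\Big\}^{1/2}|\xi|^2|\hat u_0(\xi)|^2\dd\xi .
$$
Then $e$ is positive and of class $\mathcal C^1$, with $|Re'(R)|\le\f12e(R)$. Moreover,
\begin{equation}\label{Dini}
 \lim_{R\to\infty}e(R)=0,\qquad\int_0^\infty e(R)\f{\mathrm dR}R=4\|\nabla u_0\|_2^2<\infty .
\end{equation}
Write $u_0=u'+u''$, where $u'$ carries the frequencies $|\xi|\le1/R$. Then
$$
 \|u''\|_2^2\le e(R)R^2,\qquad\|u'\|_\infty^2\le C_1e(R)R^{2-N},\qquad\|u'\|_{2^*}\to0\ \text{ as }R\to\infty,
$$
with $C_1=C_1(N)$. The second bound follows from the Cauchy--Schwarz inequality and $N\ge3$.

For $t>0$, define $R=R(t)$ by
$$
 e(R)R^4=tY(t).
$$
The left side is increasing in $R$, and $R(t)\to\infty$ as $t\to\infty$. Apply \eqref{sc} with $L^2:=e(R)R^2$. For large $t$, the rescaled solution satisfies the hypotheses of Lemma \ref{inf} on $[0,t/L^2]$, with $e(R)^{-1/2}$ in place of $R$. Scaling back and using $H(t)>\rho_0$, we obtain $Y(t)\le CL^2\sqrt{H(t)}$, with $C$ independent of $t$.

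Since $L^4=e(R)\,tY$ and $H=Y'$, this gives, for all large $t$,
$$
 \f1t\le Ce(R)\f{Y'}Y\le Ce(R)\f{\mathrm d}{\mathrm dt}\log(tY)\le5C\,e(R)\f{R'}R .
$$
The right side is integrable at $t=\infty$ by \eqref{Dini}, while the left side is not. This contradiction completes the proof.
\end{proof}

\end{document}
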